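\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\Leb}{\mathscr{L}}
\newcommand{\Prob}{\mathscr{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Adm}{\mathsf{Adm}}
\newcommand{\de}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{\textbf{On the existence of Optimal Transport maps for arbitrary norms in finite and infinite dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

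\begin{document}
\maketitle

\begin{abstract}
We show that a secondary variational problem selects a unique optimal plan, induced by a map, for three classes of degenerate cost functions. The first consists of the \emph{uncrossing} costs on $\R^N$, which include all lower semicontinuous convex costs $h(y-x)\in[0,\infty]$ and all continuous costs whose mixed Hessian has negative semidefinite symmetric part. The second consists of the non-decreasing concave functions of a norm on $\R^N$, for mutually singular marginals. In both cases the first marginal is absolutely continuous. The third consists of all lower semicontinuous convex costs on a separable Banach space, for marginals which are absolutely continuous with respect to a log-concave measure. In particular, under these assumptions $L^p$-optimal transport maps exist for every norm on $\R^N$ when $0<p\le\infty$, and in every separable Banach space when $1\le p\le\infty$. This covers the classical Wiener space with the supremum norm.
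\end{abstract}

\section{Introduction}

Let $X$ be a separable Banach space, for instance $\R^N$. By a cost function we always mean a lower semicontinuous function with values in $[0,\infty]$. Given two Borel probability measures $\mu,\nu\in\Prob(X)$ and a cost function $c$ on $X\times X$, Monge's problem asks for an \emph{optimal transport map}, that is, a minimiser of
\begin{equation}\label{M}
\inf\left\{\int_X c(x,T(x))\de\mu(x) : T:X\to X\text{ Borel},\ T_\#\mu=\nu\right\}.\tag{M}
\end{equation}
Kantorovich's relaxation replaces maps by the set $\Adm(\mu,\nu)$ of measures on $X\times X$ with marginals $\mu$ and $\nu$:
\begin{equation}\label{K}
\mathscr C(\mu,\nu):=\min\{c[\pi]:\pi\in\Adm(\mu,\nu)\},\qquad c[\pi]:=\int c\de\pi.\tag{K}
\end{equation}
The minimum exists by weak compactness, and we call the minimisers $c$-optimal plans. We use the same terms for finite measures of equal mass. If an optimal plan is \emph{induced by a map}, meaning that it has the form $(\id,T)_\#\mu$, then $T$ solves \eqref{M}.

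For $X=\R^N$ and $\mu\ll\Leb^N$, optimal maps were constructed by Brenier \cite{Brenier} for the square of the Euclidean norm $|\cdot|$. Gangbo and McCann \cite{GM} treated strictly convex functions of $y-x$ and strictly concave functions of $|y-x|$, see also \cite{PPS}. Without strict convexity there are in general many optimal plans, and one has to be selected. For the cost $\norm{y-x}$ this was done by Ambrosio, Kirchheim and Pratelli \cite{AKP} for crystalline norms and by Champion and De Pascale \cite{CDP} for all norms, see also \cite{BD}. We refer to \cite{CDS} for $\norm{y-x}^p$ in the plane, and to \cite{CDJ,JS} for the $L^\infty$ problem and for convex constraints. Liu, Magnabosco and Xia \cite[Theorem 5.1]{LMX} considered the costs $f(g(y-x))$, with $f$ increasing and strictly convex and $g$ convex and \emph{cylinder-like}. They showed that the optimal plan of least quadratic cost is unique and induced by a map. Their condition fails for the double cone norm on $\R^3$.

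The most general existence theorem we know for convex costs on $\R^N$ is due to Bianchini and Bardelloni \cite{BB}. It covers $h(y-x)$ for every real-valued convex superlinear $h$, and hence $\norm{y-x}^p$ for every norm and $p>1$. An extension to other convex $h$ is outlined there in a remark. Their map minimises the quadratic cost among the plans subordinate to a Sudakov decomposition, which is built from a given optimal plan and the faces of the epigraph of $h$. In infinite dimension, the results we know concern strictly convex norms: Hilbert norms \cite{AGS}, the Cameron--Martin norm with $p=2$ (Feyel and \"Ust\"unel \cite{FU}) and $p=1$ (Cavalletti \cite{Cav}), and Sobolev-type norms on the Wiener space (Nolot \cite{Nolot}). For the supremum norm, \cite{Nolot} establishes convexity of the entropy.

Our main result, Theorem \ref{thm:main}, gives the conclusion of \cite{LMX} in three settings.
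\begin{itemize}
\item[(a)] On $\R^N$, for $\mu\ll\Leb^N$, every \emph{uncrossing} cost and every strictly uncrossing secondary cost. This removes the cylinder-like assumption. It also goes beyond \cite{BB}, since an uncrossing cost need not be convex or a function of $y-x$.
\item[(b)] On $\R^N$, for $\mu\ll\Leb^N$, $\mu\perp\nu$ and every non-decreasing concave function of an arbitrary norm, such as $\norm{y-x}^p$ with $0<p<1$.
\item[(c)] On any separable Banach space, for every convex cost $h(y-x)$, when $\mu$ and $\nu$ are absolutely continuous with respect to the same log-concave measure.
\end{itemize}
In each setting an optimal map exists as soon as $\mathscr C(\mu,\nu)<\infty$ (Corollary \ref{cor:existence}). For convex costs on $\R^N$ with quadratic secondary cost, (a) overlaps with \cite{CDP,BD,BB} and mainly offers a short proof. To our knowledge, the general form of (a) is new, and so are (b) and (c). Examples \ref{ex:concave} and \ref{ex:cone} show that the assumptions on $\nu$ in (b) and (c) cannot be dropped.

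As in \cite{AKP,CDP,LMX}, we minimise a second cost among the optimal plans. We make no use, however, of the shape of the set where strict convexity fails. If a minimiser splits mass, it contains two pieces with the same first marginal. We replace each piece by an equally good one whose interpolation at a small time has almost the same density bound as that marginal. The two interpolations must be mutually singular, and there is not enough room for both. This way of reaching a contradiction is due to Gigli \cite{Gigli}, and was developed for (essentially) non-branching spaces in \cite{RS,CH,CM,Kell}, where pieces of optimal plans are also exchanged. The point here is that the secondary problem can take the place of the non-branching assumption, while the density bound is needed for only one of its solutions and can therefore be obtained by approximation.

We need cyclical monotonicity only in the following classical form, see \cite[Theorem 5.10]{Villani}.

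\begin{prop}\label{prop:monotone}
Let $A,B\subseteq X$ be compact, let $c$ be finite and continuous on $A\times B$, and let $\pi$ be a $c$-optimal plan concentrated on $A\times B$. Then, for all $(x,y),(x',y')\in\supp\pi$,
\[
c(x,y)+c(x',y')\le c(x,y')+c(x',y).
\]
\end{prop}

\section{Uncrossing cost functions}

This section is devoted to the costs for which two particles that meet on their way lose nothing by exchanging destinations. For $t\in(0,1)$ we write $e_t(x,y):=(1-t)x+ty$.

\begin{definition}
Let $A,B\subseteq X$ and $Z:A\times B\to X$. A cost $c$ \emph{uncrosses} $Z$ if
\begin{equation}\label{eq:U}
c(x,y')+c(x',y)\le c(x,y)+c(x',y')\qquad\text{whenever }Z(x,y)=Z(x',y').
\end{equation}
It does so \emph{strictly} if, in addition, the inequality is strict whenever $(x,y)\ne(x',y')$ and the right-hand side is finite.

A cost on $X\times X$ is \emph{uncrossing} if it is the pointwise limit of a non-decreasing sequence of finite continuous costs, each of which uncrosses every $e_t$. It is \emph{strictly uncrossing} if, in addition, it strictly uncrosses every $e_t$.
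\end{definition}

\begin{remark}
An uncrossing cost uncrosses every $e_t$, as \eqref{eq:U} passes to the limit. Sums and positive multiples of uncrossing costs are uncrossing.
\end{remark}

\begin{prop}\label{prop:examples}
The following costs are uncrossing:
\begin{itemize}
\item[(i)] $c(x,y)=h(y-x)$, where $h:X\to[0,\infty]$ is convex and lower semicontinuous;
\item[(ii)] any continuous $c:\R^N\times\R^N\to[0,\infty)$ such that, for every $w\in\R^N$, we have $\sum_{i,j}w_iw_j\,\partial_{x_i}\partial_{y_j}c\le0$ in the sense of distributions.
\end{itemize}
In (i), if $h$ is strictly convex on $\{h<\infty\}$, then $c$ is strictly uncrossing.
\end{prop}

\begin{proof}
Suppose that $e_t(x,y)=e_t(x',y')$, and set $v=y-x$ and $v'=y'-x'$. Then
\[
y-x'=(1-t)v+tv',\qquad y'-x=tv+(1-t)v',
\]
and $v\neq v'$ unless $(x,y)=(x',y')$.

(i) These identities give \eqref{eq:U} for every convex function of $y-x$, and its strict version in the strictly convex case. By the Hahn--Banach theorem and the Lindel\"of property of $X\times\R$, there are $\ell_j\in X^*$ and $a_j\in\R$ with $h=\sup_j(\ell_j+a_j)$. Thus $h$ is the non-decreasing limit of the continuous convex functions
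\begin{equation}\label{eq:hn}
h_n:=\max\{0,\ell_1+a_1,\dots,\ell_n+a_n\}.
\end{equation}

(ii) Mollification preserves the assumption, so it suffices to prove \eqref{eq:U} for smooth $c$. With $w=v-v'$ we have $x'=x+tw$ and $y=y'+(1-t)w$. Setting $F(a,b)=c(x+aw,y'+bw)$, we obtain
\[
c(x,y')+c(x',y)-c(x,y)-c(x',y')=\int_0^t\int_0^{1-t}\partial_a\partial_bF\de b\de a\le0.\qedhere
\]
\end{proof}

\begin{example}
Every cost $f(g(y-x))$ considered in \cite{LMX} is of type (i), and it remains so if $g$ is convex but not cylinder-like. For an example which is not translation invariant, let $\Phi:\R^N\to\R^N$ be continuous and monotone. If $e_t(x,y)=e_t(x',y')$, then $\langle x-x',\Phi(y)-\Phi(y')\rangle\le0$, which is \eqref{eq:U} for $|x-\Phi(y)|^2$. Hence $\norm{y-x}^p+|x-\Phi(y)|^2$ is uncrossing for every norm and every $p\geq 1$.
\end{example}

Concave costs call for a different interpolation, in which a particle moves more slowly the farther it has to go. Given a norm $\norm{\cdot}$ on $\R^N$, define
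\begin{equation}\label{eq:kstar}
k_*(x,y):=|y-x|+\norm{y-x}^{1/2}.
\end{equation}

\begin{prop}\label{prop:concave}
Let $A,B\subseteq\R^N$ be disjoint non-empty compact sets, let $r_0>0$ be their distance with respect to $\norm{\cdot}$, and let $t\in(0,1)$. Define $Z_t:A\times B\to\R^N$ by
\begin{equation}\label{eq:Zt}
Z_t(x,y):=x+t\,r_0^2\,\frac{y-x}{\norm{y-x}^2}.
\end{equation}
Then:
\begin{itemize}
\item[(i)] $f(\norm{y-x})$ uncrosses $Z_t$ for every non-decreasing concave $f:[0,\infty)\to[0,\infty)$;
\item[(ii)] $k_*$ strictly uncrosses $Z_t$;
\item[(iii)] $Z_t(\cdot,y)_\#(\Leb^N|_A)\le(1-t)^{-N}\Leb^N$ for every $y\in B$.
\end{itemize}
\end{prop}

\begin{proof}
Put $s=tr_0^2$. Suppose that $z=Z_t(x,y)=Z_t(x',y')$ and, by symmetry, that $r:=\norm{y-x}\le r':=\norm{y'-x'}$. The point $z$ lies in the open segments from $x$ to $y$ and from $x'$ to $y'$, with $\norm{z-x}=s/r$ and $\norm{z-x'}=s/r'$.

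(i) Let $d=s/r-s/r'\in[0,r)$. The triangle inequality through $z$ gives $\norm{y-x'}\le r-d$ and $\norm{y'-x}\le r'+d$. By monotonicity and concavity,
\begin{equation}\label{eq:conc}
f(\norm{y-x'})+f(\norm{y'-x})\le f(r-d)+f(r'+d)\le f(r)+f(r').
\end{equation}

(ii) The Euclidean triangle inequality through $z$ gives
\begin{equation}\label{eq:eucl}
|y-x'|+|y'-x|\le|y-x|+|y'-x'|,
\end{equation}
with equality only if $y-x$ is a positive multiple of $y'-x'$. For $f(r)=\sqrt r$, equality in \eqref{eq:conc} forces $d=0$, that is, $r=r'$. If both equalities hold, then $y-x=y'-x'$, and so $(x,y)=(x',y')$ by \eqref{eq:Zt}.

(iii) In polar coordinates for $\norm{\cdot}$ centred at $y$, the measure $\Leb^N$ is the product of $r^{N-1}\de r$ and a measure on the unit sphere. The map $Z_t(\cdot,y)$ fixes the direction and sends $r$ to $R(r)=r-s/r$. For $r\ge r_0$ we have $R'(r)\ge1$ and $R(r)\ge(1-t)r$. Hence $\Leb^N(Z_t(E,y))\ge(1-t)^{N-1}\Leb^N(E)$ for all Borel $E\subseteq A$, which implies the claim.
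\end{proof}

\section{Optimal plans with bounded interpolation}

In this section $A,B\subseteq X$ are compact, and $\alpha,\beta$ are finite measures of equal mass concentrated on $A$ and $B$ respectively. We look for one optimal plan $\sigma\in\Adm(\alpha,\beta)$ satisfying a bound of the form $Z_\#\sigma\le\lambda$. If $Z:A\times B\to X$ is continuous and $\lambda$ is finite on compact sets, such a bound is preserved under weak limits of measures on $A\times B$. We combine this fact with the stability of optimality.

\begin{prop}\label{prop:stability}
Let $c_n$ be finite continuous costs on $A\times B$ and let $\beta_n$ be concentrated on $B$. Let $\sigma_n\in\Adm(\alpha,\beta_n)$ be $c_n$-optimal plans converging weakly to $\sigma\in\Adm(\alpha,\beta)$. Then $\sigma$ is $c$-optimal in each of the following cases:
\begin{itemize}
\item[(i)] $c_n\to c$ uniformly on $A\times B$;
\item[(ii)] $c_n\uparrow c$ on $A\times B$ and $\beta_n=\beta$ for all $n$.
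\end{itemize}
\end{prop}

\begin{proof}
Case (i) is contained in \cite[Theorem 5.20]{Villani}. In case (ii), for $\tau\in\Adm(\alpha,\beta)$ and $j\le n$ we have $c_j[\sigma_n]\le c_n[\sigma_n]\le c_n[\tau]\le c[\tau]$. Let first $n\to\infty$ and then $j\to\infty$.
\end{proof}

The first bound depends on the dimension but requires nothing of $\beta$. The approximation by discrete targets is borrowed from \cite{CDP,San}.

\begin{prop}\label{prop:onesided}
Let $X=\R^N$ and $\alpha=\Leb^N|_A$. Let $Z:A\times B\to\R^N$ be continuous, with $Z(\cdot,y)_\#\alpha\le\kappa\Leb^N$ for every $y\in B$, and assume that some finite continuous cost $k_0$ strictly uncrosses $Z$. Let $c$ be the limit on $A\times B$ of a non-decreasing sequence of finite continuous costs which uncross $Z$. Then some $c$-optimal plan $\sigma\in\Adm(\alpha,\beta)$ satisfies $Z_\#\sigma\le\kappa\Leb^N$.
\end{prop}

\begin{proof}
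By Proposition \ref{prop:stability}(ii) we may assume that $c$ is finite and continuous. Take measures $\beta_n\to\beta$ with the same mass as $\beta$ and with finite support in $B$. Let $\sigma_n\in\Adm(\alpha,\beta_n)$ be optimal for $c+k_0/n$. This cost strictly uncrosses $Z$, so $Z$ is injective on $\supp\sigma_n$ by Proposition \ref{prop:monotone}.

Write $\sigma_n=\sum_j\alpha_j\otimes\delta_{y_j}$, with distinct points $y_j$ and $\alpha_j\le\alpha$. Each measure $Z(\cdot,y_j)_\#\alpha_j$ is at most $\kappa\Leb^N$. These measures are concentrated on the pairwise disjoint compact sets $Z(\supp\alpha_j\times\{y_j\})$, so their sum $Z_\#\sigma_n$ is also at most $\kappa\Leb^N$. By Proposition \ref{prop:stability}(i), any limit point of $(\sigma_n)$ has the required properties.
\end{proof}

The second bound is independent of the dimension. A measure $\m\in\Prob(X)$ is \emph{log-concave} if $\m((1-t)E+tF)\ge\m(E)^{1-t}\m(F)^t$ for all compact $E,F$ and all $t\in(0,1)$. We use the following results of Borell \cite{Borell1,Borell2}. Gaussian measures are log-concave. Continuous linear images of log-concave measures are log-concave. A log-concave measure on $\R^n$ has a log-concave density with respect to the Lebesgue measure on the affine hull of its support.

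The Jacobian estimate in the next proof is that of McCann \cite{McCann}, see also \cite[Theorem 6.2.7]{AGS}. Estimates of this kind were carried to the Wiener space by finite-dimensional projection in \cite{Cav}. For powers of the norm, optimal plans with good affine interpolations relative to a log-concave measure also appear in \cite[Theorem 2.4]{Clos}.

\begin{prop}\label{prop:twosided}
Let $\m\in\Prob(X)$ be log-concave and assume that $\alpha\le\m$ and $\beta\le M\m$. Let $h:X\to[0,\infty]$ be convex and lower semicontinuous, and let $t\in(0,1)$. Then some plan $\sigma\in\Adm(\alpha,\beta)$ which is optimal for $h(y-x)$ satisfies $(e_t)_\#\sigma\le M^t\m$.
\end{prop}

\begin{proof}
\underline{Step 1}: \emph{$X=\R^n$ and $h$ is finite.} After a translation and a restriction to a subspace, we may assume that $\m=w\Leb^n$ with $w$ log-concave (if $\m$ is a Dirac mass there is nothing to prove). By Proposition \ref{prop:stability}(i) we may mollify $h$ and add a small multiple of $|\cdot|^2$. So we assume that $h$ is smooth and uniformly convex, and in particular that $\nabla h$ is a diffeomorphism of $\R^n$.

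Let $\sigma$ be an optimal plan. By Kantorovich duality \cite[Theorem 5.10]{Villani} there is a continuous $\psi:B\to\R$ such that the locally semiconcave function
\[
\varphi(x):=\min_{y\in B}\{h(y-x)-\psi(y)\},\qquad x\in\R^n,
\]
satisfies $\varphi(x)+\psi(y)=h(y-x)$ on $\supp\sigma$. By Alexandrov's theorem \cite[Theorem 14.25]{Villani}, at almost every point $\varphi$ has a second order expansion and $\nabla\varphi$, restricted to the set where it exists, is differentiable with symmetric differential $D^2\varphi$. Let $E\subseteq\supp\alpha$ be a Borel set of such points with full $\alpha$-measure.

For $x\in E$ there is $y$ with $(x,y)\in\supp\sigma$, and the function $h(y-\cdot)-\varphi$ has a minimum at $x$. Therefore
\[
y=T(x):=x+(\nabla h)^{-1}(-\nabla\varphi(x)),\qquad D^2\varphi(x)\le Q:=D^2h(T(x)-x).
\]
In particular $\sigma=(\id,T)_\#\alpha$. The matrix $DT(x)=Q^{-1}(Q-D^2\varphi(x))$ is similar to a positive semidefinite symmetric matrix, so its eigenvalues $\lambda_i$ are real and non-negative. For $T_t:=(1-t)\id+tT$ this gives
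\begin{equation}\label{eq:det}
\det DT_t=\prod_i(1-t+t\lambda_i)\ge\prod_i\lambda_i^t=(\det DT)^t\qquad\text{on }E.
\end{equation}

The set $E$ is a countable union of Borel sets on which $T$ is Lipschitz, so the area formula applies. For every Borel $E'\subseteq E$ it yields
\[
\alpha(E')\le\beta(T(E'))\le M\int_{T(E')}w\de x\le M\int_{E'}w(T)\det DT\de x.
\]
Thus the Lebesgue density $\rho$ of $\alpha$ satisfies both $\rho\le w$ and $\rho\le Mw(T)\det DT$ almost everywhere on $E$. By \eqref{eq:det} and the log-concavity of $w$,
\[
\rho\le M^t\,w^{1-t}\,w(T)^t(\det DT)^t\le M^t\,w(T_t)\det DT_t\qquad\text{a.e.\ on }E.
\]
By Propositions \ref{prop:monotone} and \ref{prop:examples}, $e_t$ is injective on $\supp\sigma$, so $T_t$ is injective on $E$. Using the area formula again, for every Borel set $F$ we get
\[
(e_t)_\#\sigma(F)=\int_{E\cap T_t^{-1}(F)}\rho\de x\le M^t\int_Fw\de x=M^t\m(F).
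\]

\underline{Step 2}: \emph{the general case.} Take $\ell_j$ and $h_n$ as in \eqref{eq:hn}, and choose $\ell_j'\in X^*$ with $\norm{x}=\sup_j\ell'_j(x)$ for all $x\in X$. Let
\[
P_n:=(\ell_1,\ell_1',\dots,\ell_n,\ell_n'):X\to\R^{2n}.
\]
Then $h_n=\tilde h_n\circ P_n$ for a convex function $\tilde h_n:\R^{2n}\to[0,\infty)$. Step 1 provides a plan $\tilde\sigma_n$ between $(P_n)_\#\alpha$ and $(P_n)_\#\beta$ which is optimal for $\tilde h_n$ and satisfies $(e_t)_\#\tilde\sigma_n\le M^t(P_n)_\#\m$. Let $(\alpha_\xi)$ and $(\beta_\zeta)$ be the disintegrations of $\alpha$ and $\beta$ with respect to $P_n$, and define
\[
\sigma_n:=\int\alpha_\xi\otimes\beta_\zeta\de\tilde\sigma_n(\xi,\zeta)\in\Adm(\alpha,\beta).
\]
We have $(P_n\times P_n)_\#\sigma_n=\tilde\sigma_n$. The $h_n$-cost of any plan equals the $\tilde h_n$-cost of its image under $P_n\times P_n$, so $\sigma_n$ is optimal for $h_n$. By Proposition \ref{prop:stability}(ii), a limit point $\sigma$ of $(\sigma_n)$ is optimal for $h$.

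For $j\le n$ the map $P_j$ is a linear function of $P_n$, and hence $(P_j\circ e_t)_\#\sigma_n\le M^t(P_j)_\#\m$. This inequality passes to $\sigma$. Thus $(e_t)_\#\sigma\le M^t\m$ on the algebra of the sets $P_j^{-1}(F)$, with $j\ge1$ and $F$ Borel. The $\sigma$-algebra generated by these sets contains all balls, so it is the Borel $\sigma$-algebra of $X$. The monotone class theorem concludes the proof.
\end{proof}

\section{The secondary variational problem}

Let $c$ and $k$ be two costs on $X\times X$, and let $\mu,\nu$ be finite measures of equal mass. Following the notation of \cite{LMX}, we denote by $\Pi_1(\mu,\nu)$ the set of $c$-optimal plans and by $\Pi_2(\mu,\nu)$ the set of solutions of
\begin{equation}\label{eq:second}
\min\{k[\pi]:\pi\in\Pi_1(\mu,\nu)\}.
\end{equation}
Both sets are convex, weakly compact and non-empty. We say that \eqref{eq:second} is \emph{finite} if $c[\pi]+k[\pi]<\infty$ for some $\pi\in\Pi_1(\mu,\nu)$, and hence for every $\pi\in\Pi_2(\mu,\nu)$. Any uniqueness statement needs an assumption of this kind, because $\Pi_2=\Pi_1$ when all optimal plans have infinite $k$-cost.

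The first of the two facts we need is standard, compare \cite{AKP}.

\begin{prop}\label{prop:perturb}
Assume that \eqref{eq:second} is finite, and let $\pi_\varepsilon\in\Adm(\mu,\nu)$ be optimal for $c+\varepsilon k$. Then every weak limit point of $\pi_\varepsilon$ as $\varepsilon\downarrow0$ belongs to $\Pi_2(\mu,\nu)$.
\end{prop}

\begin{proof}
Fix $\pi\in\Pi_2(\mu,\nu)$. We have $c[\pi_\varepsilon]+\varepsilon k[\pi_\varepsilon]\le c[\pi]+\varepsilon k[\pi]<\infty$ and $c[\pi_\varepsilon]\ge c[\pi]$. Hence $k[\pi_\varepsilon]\le k[\pi]$ and $c[\pi_\varepsilon]\to c[\pi]$. The claim follows by lower semicontinuity.
\end{proof}

The second is our substitute for a non-branching assumption.

\begin{prop}\label{prop:singular}
Assume that \eqref{eq:second} is finite and let $\pi\in\Pi_2(\mu,\nu)$. Let $A,B_1,B_2$ be compact with $B_1\cap B_2=\emptyset$, and let $Z:A\times(B_1\cup B_2)\to X$ be continuous. Suppose that $c$ uncrosses $Z$ and that $k$ strictly uncrosses $Z$. If $\sigma_1,\sigma_2$ are measures concentrated on $A\times B_1$ and $A\times B_2$ respectively, and $\sigma_1+\sigma_2\le\pi$, then $Z_\#\sigma_1\perp Z_\#\sigma_2$.
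\end{prop}

\begin{proof}
Suppose that $\lambda:=Z_\#\sigma_1\wedge Z_\#\sigma_2$ is not zero. Let $(\sigma_{i,z})_z$ be the disintegration of $\sigma_i$ with respect to $Z$, and set
\[
\theta:=\int\sigma_{1,z}\otimes\sigma_{2,z}\de\lambda(z).
\]
This non-zero measure is concentrated on the quadruples $(x,y,x',y')$ with $Z(x,y)=Z(x',y')$ and $y\ne y'$. The measures
\[
\tau:=(x,y)_\#\theta+(x',y')_\#\theta,\qquad\tau':=(x,y')_\#\theta+(x',y)_\#\theta
\]
have the same marginals, and $\tau\le\sigma_1+\sigma_2\le\pi$. In particular $c[\tau]$ and $k[\tau]$ are finite. Integrating \eqref{eq:U} and its strict version with respect to $\theta$, we find $c[\tau']\le c[\tau]$ and $k[\tau']<k[\tau]$. Thus $\pi-\tau+\tau'$ belongs to $\Pi_1(\mu,\nu)$ and has smaller $k$-cost than $\pi$, a contradiction.
\end{proof}

\section{Proof of the main result}

\begin{theorem}\label{thm:main}
Let $\mu,\nu\in\Prob(X)$ and assume one of the following.
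\begin{itemize}
\item[(a)] $X=\R^N$ and $\mu\ll\Leb^N$. The cost $c$ is uncrossing and $k$ is strictly uncrossing.
\item[(b)] $X=\R^N$, $\mu\ll\Leb^N$ and $\mu\perp\nu$. The cost is $c(x,y)=f(\norm{y-x})$, where $\norm{\cdot}$ is any norm and $f:[0,\infty)\to[0,\infty)$ is non-decreasing and concave, and $k=k_*$ is given by \eqref{eq:kstar}.
\item[(c)] $X$ is a separable Banach space and $\mu,\nu\ll\m$ for a log-concave $\m\in\Prob(X)$. The costs are $c(x,y)=h(y-x)$ and $k(x,y)=q(y-x)$, where $h,q:X\to[0,\infty]$ are convex and lower semicontinuous, and $q$ is strictly convex on $\{q<\infty\}$.
\end{itemize}
If \eqref{eq:second} is finite, then $\Pi_2(\mu,\nu)$ consists of a single plan, and this plan is induced by a map.
\end{theorem}

\begin{proof}
In cases (a) and (b) put $\m:=\Leb^N$. The set $\Pi_2(\mu,\nu)$ is convex, and the average of two distinct plans induced by maps is not induced by a map. So it is enough to prove that every $\pi\in\Pi_2(\mu,\nu)$ is induced by a map. Write $\pi=\int\delta_x\otimes\pi_x\de\mu(x)$, and suppose that $\pi_x$ is not a Dirac mass for all $x$ in a set of positive $\mu$-measure.

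\medskip
\underline{Step 1}: \emph{two pieces with the same first marginal.} By separability there are disjoint open balls $U_1,U_2$ such that $\pi_x(U_1)\pi_x(U_2)>0$ on a set of positive $\mu$-measure. Exhaust each $U_i$, up to a $\nu$-null set, by an increasing sequence of compact subsets. In case (b) take these inside a Borel set $S$ with $\nu(S)=1$ and $\mu(S)=0$. In case (c) take them so that $\mathrm d\nu/\mathrm d\m$ is bounded on each of them. A $\nu$-null set is $\pi_x$-null for $\mu$-almost every $x$. Hence two of these compact sets, $B_1\subseteq U_1$ and $B_2\subseteq U_2$, satisfy $\pi_x(B_1)\pi_x(B_2)>0$ on a set of positive $\mu$-measure.

Let $\rho=\mathrm d\mu/\mathrm d\m$. By inner regularity there are $\eta>0$ and a compact set $A$, disjoint from $S$ in case (b), such that $0<\m(A)<\infty$ and
\[
\rho(x)\,\pi_x(B_i)\ge\eta\qquad\text{for all }x\in A,\ i=1,2.
\]
Define
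\[
\alpha:=\m|_A,\qquad\gamma_i:=\int\delta_x\otimes\frac{\pi_x|_{B_i}}{\pi_x(B_i)}\de\alpha(x),
\]
and let $\beta_i$ be the second marginal of $\gamma_i$. Then $\gamma_i\in\Adm(\alpha,\beta_i)$ and $\eta\gamma_i\le\pi|_{A\times B_i}$. In particular $\eta(\gamma_1+\gamma_2)\le\pi$ and $c[\gamma_i]+k[\gamma_i]<\infty$. In case (c) we also have $\beta_i\le\eta^{-1}\nu|_{B_i}\le M\m$ for some $M\in[1,\infty)$.

For every $\sigma\in\Adm(\alpha,\beta_i)$ the measure $\pi+\eta(\sigma-\gamma_i)$ belongs to $\Adm(\mu,\nu)$. Comparing it with $\pi$, we get $c[\sigma]\ge c[\gamma_i]$, and also $k[\sigma]\ge k[\gamma_i]$ in case of equality. So $\gamma_i\in\Pi_2(\alpha,\beta_i)$, and the secondary problem between $\alpha$ and $\beta_i$ is finite.

\medskip
\underline{Step 2}: \emph{replacing the pieces.} Let $B=B_1\cup B_2$ and fix $t\in(0,1)$. In cases (a) and (c) let $Z_t$ be the restriction of $e_t$ to $A\times B$. In case (b), where $A\cap B=\emptyset$, let $Z_t$ be the map \eqref{eq:Zt}. In all cases $c$ uncrosses $Z_t$ and $k$ does so strictly, by assumption or by Propositions \ref{prop:examples} and \ref{prop:concave}. Set $\kappa_t=(1-t)^{-N}$ in cases (a) and (b), and $\kappa_t=M^t$ in case (c).

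For every $\varepsilon>0$ and $i=1,2$, some $(c+\varepsilon k)$-optimal plan $\sigma\in\Adm(\alpha,\beta_i)$ satisfies
\begin{equation}\label{eq:bound}
(Z_t)_\#\sigma\le\kappa_t\m.
\end{equation}
In case (a) this follows from Proposition \ref{prop:onesided} with $k_0=|y-x|^2$, since $e_t(\cdot,y)$ is a homothety of ratio $1-t$. In case (b) it follows from the same proposition with $k_0=k_*$, by Proposition \ref{prop:concave} and the continuity of $f$ on $(0,\infty)$. In case (c) it is Proposition \ref{prop:twosided} applied to $h+\varepsilon q$.

Letting $\varepsilon\downarrow0$ and using Proposition \ref{prop:perturb}, we obtain plans $\sigma_i^t\in\Pi_2(\alpha,\beta_i)$ which satisfy \eqref{eq:bound}. The plans $\sigma_i^t$ and $\gamma_i$ have the same marginals, the same $c$-cost and the same $k$-cost. Therefore
\[
\pi^t:=\pi-\eta(\gamma_1+\gamma_2)+\eta(\sigma_1^t+\sigma_2^t)\in\Pi_2(\mu,\nu),\qquad\eta(\sigma_1^t+\sigma_2^t)\le\pi^t.
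\]

\medskip
\underline{Step 3}: \emph{the contradiction.} By Proposition \ref{prop:singular}, applied to $\pi^t$ and $\eta\sigma_i^t$, the measures $(Z_t)_\#\sigma_1^t$ and $(Z_t)_\#\sigma_2^t$ are mutually singular. Each is at most $\kappa_t\m$, and hence so is their sum. This sum has mass $2\m(A)$. Moreover $\norm{Z_t(x,y)-x}\le Dt$ on $A\times B$, where $D=\max_{A\times B}\norm{y-x}$. So the sum is concentrated on the closed $Dt$-neighbourhood $A_t$ of $A$, and
\[
2\m(A)\le\kappa_t\,\m(A_t)\qquad\text{for every }t\in(0,1).
\]
As $t\downarrow0$ we have $\kappa_t\to1$ and, since $A$ is compact, $\m(A_t)\to\m(A)$. This contradicts $0<\m(A)<\infty$.
\end{proof}

\begin{remark}\label{rem:shift}
The theorem remains true if $k$ is replaced by a non-negative cost of the form $k(x,y)+a(x)+b(y)$, with $a,b:X\to\R$ continuous, and finiteness of \eqref{eq:second} is required only for the new cost. Indeed, this change affects neither \eqref{eq:U} nor the $(c+\varepsilon k)$-optimal plans between compactly supported measures, so the same proof applies.
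\end{remark}

This observation removes every integrability assumption on the secondary cost from the existence statement.

\begin{corollary}\label{cor:existence}
Let $X$, $\mu$, $\nu$ and $c$ be as in one of the three cases of Theorem \ref{thm:main}. If $\mathscr C(\mu,\nu)<\infty$, then some $c$-optimal plan is induced by a map.
\end{corollary}

\begin{proof}
In case (b) let $q(v)=|v|+\norm v^{1/2}$. In cases (a) and (c) let $q(v)=(1+\norm{Jv}_{\ell^2}^2)^{1/2}$, where $J:X\to\ell^2$ is bounded, linear and injective; this function is strictly convex and Lipschitz. In all cases $q(y-x)$ is a secondary cost allowed by Theorem \ref{thm:main}, and there is $L$ such that $|q(y-x)-q(y)|\le L(1+\norm x)$ for all $x,y$. Hence
\[
k(x,y):=q(y-x)-q(y)+L(1+\norm x)
\]
satisfies $0\le k(x,y)\le2L(1+\norm x)$. If $\mu$ has bounded support, the claim follows from Remark \ref{rem:shift}.

In general, take an optimal plan $\pi$ and restrict it to the sets $X_n\times X$, where $X_n=\{n-1\le\norm x<n\}$. After normalisation, the marginals of each non-zero restriction satisfy the same assumptions as $\mu$ and $\nu$. So there is a map $T_n$ inducing an optimal plan between them. The map $T$ equal to $T_n$ on $X_n$ sends $\mu$ to $\nu$, and its cost is at most $c[\pi]$.
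\end{proof}

We now turn to powers of a norm. The $L^p$ problem is \eqref{K} with $c(x,y)=\norm{y-x}^p$ if $p<\infty$, and the minimisation of the $\pi$-essential supremum of $\norm{y-x}$ if $p=\infty$.

\begin{corollary}
If the $L^p$ problem between $\mu$ and $\nu$ has finite value, it has a solution induced by a map in each of the following cases:
\begin{itemize}
\item[(i)] $\norm{\cdot}$ is any norm on $\R^N$, $0<p\le\infty$, $\mu\ll\Leb^N$, and $\mu\perp\nu$ if $p<1$;
\item[(ii)] $(X,\norm{\cdot})$ is any separable Banach space, $1\le p\le\infty$, and $\mu,\nu\ll\m$ for a log-concave $\m\in\Prob(X)$.
\end{itemize}
In particular, (ii) applies to $C([0,1])$ with the supremum norm and the Wiener measure.
\end{corollary}

\begin{proof}
For $p<\infty$ apply Corollary \ref{cor:existence}. For $p=\infty$, the optimal value $R$ is attained by weak compactness. Apply Corollary \ref{cor:existence} to the convex function $h$ equal to $0$ on $\{\norm v\le R\}$ and to $\infty$ elsewhere.
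\end{proof}

\begin{remark}
The setting of \cite[Theorem 5.1]{LMX} is case (a) with $c=f(g(y-x))$ and $k=|y-x|^2$. The choice $k=c$ in cases (a) and (c) shows that, when $\mathscr C(\mu,\nu)<\infty$, the optimal plan itself is unique if $c=h(y-x)$ with $h$ strictly convex on $\{h<\infty\}$. This allows an arbitrary closed convex constraint on $y-x$.
\end{remark}

We conclude by showing that the assumptions on $\nu$ in cases (b) and (c) cannot be omitted. The first phenomenon is well known, see \cite{GM,PPS}.

\begin{example}\label{ex:concave}
On $\R$ let $c=|y-x|^p$ with $0<p<1$, $\mu=\Leb^1|_{[0,1]}$ and $\nu=\frac12(\mu+\delta_2)$. For $x\in[0,1]$ we have $|x-2|^p-|y-2|^p\le|y-x|^p$, with equality exactly when $y\in\{x,2\}$. The plan which leaves half of the mass at rest and sends the other half to $2$ achieves equality, and therefore so does every optimal plan. The set $E$ of fixed points of an optimal map would then satisfy $\mu|_E=\mu/2$, which is impossible.
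\end{example}

\begin{example}\label{ex:cone}
Let $1<p<\infty$ and write $|\cdot|$ for the norm of $\ell^2$. Equip $X=\ell^2\times\R$ with the norm $\norm{(w,s)}=|w|+|s|$, an infinite-dimensional version of the double cone norm of \cite{LMX}. Let $\xi_0,\xi_1,\dots$ be independent standard normal variables, and let $\mu$ be the law of $((\xi_j/j)_{j\ge1},\xi_0)$. This is a non-degenerate Gaussian measure. By the law of large numbers it is concentrated on $S\times\R$, where
\[
S:=\Big\{w\in\ell^2:\frac1n\sum_{j=1}^nj^2w_j^2\to1\Big\}.
\]
The set $S$ does not contain $0$ and meets each half-line from the origin at most once. So, if $R(w):=w+w/|w|$, the Borel sets $S$ and $R(S)$ are disjoint. Define
\[
T_1(w,s):=(w,s+1),\qquad T_2(w,s):=(R(w),s),\qquad\nu:=\tfrac12\big((T_1)_\#\mu+(T_2)_\#\mu\big).
\]
We claim that no optimal plan for $c=\norm{y-x}^p$ is induced by a map.

The function $u(w,s)=|w|+s$ is $1$-Lipschitz and $u\circ T_i=u+1$. Hence every $\pi\in\Adm(\mu,\nu)$ satisfies
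\[
1=\int\big(u(y)-u(x)\big)\de\pi\le\int\norm{y-x}\de\pi\le c[\pi]^{1/p}.
\]
The average of the plans induced by $T_1$ and $T_2$ has cost $1$. So every optimal plan satisfies $u(y)-u(x)=\norm{y-x}=1$ almost everywhere. For $x=(w,s)$ and $y=(w',s')$, this forces $s'\ge s$ and $w'=\lambda w$ with $\lambda\ge1$. Since $w\in S$ and $w'\in S\cup R(S)$, either $w'=w$ and $y=T_1(x)$, or $w'=R(w)$ and $y=T_2(x)$. If the plan were induced by a map $T$, the set $E=\{T=T_1\}$ would satisfy
\[
(T_1)_\#(\mu|_E)=\nu|_{S\times\R}=\tfrac12(T_1)_\#\mu.
\]
Again $\mu|_E=\mu/2$, which is impossible.
\end{example}

\begin{thebibliography}{99}
\small
\bibitem{AGS} L.~Ambrosio, N.~Gigli, G.~Savar\'e. \emph{Gradient flows in metric spaces and in the space of probability measures}. Birkh\"auser, 2005.
\bibitem{AKP} L.~Ambrosio, B.~Kirchheim, A.~Pratelli. Existence of optimal transport maps for crystalline norms. \emph{Duke Math. J.} 125 (2004).
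\bibitem{BB} S.~Bianchini, M.~Bardelloni. The decomposition of optimal transportation problems with convex cost. arXiv:1409.0515.
\bibitem{BD} S.~Bianchini, S.~Daneri. On Sudakov's type decomposition of transference plans with norm costs. \emph{Mem. Amer. Math. Soc.} 251 (2018).
\bibitem{Borell1} C.~Borell. Convex measures on locally convex spaces. \emph{Ark. Mat.} 12 (1974).
\bibitem{Borell2} C.~Borell. Convex set functions in $d$-space. \emph{Period. Math. Hungar.} 6 (1975).
\bibitem{Brenier} Y.~Brenier. Polar factorization and monotone rearrangement of vector-valued functions. \emph{Comm. Pure Appl. Math.} 44 (1991).
\bibitem{CDS} G.~Carlier, L.~De Pascale, F.~Santambrogio. A strategy for non-strictly convex transport costs and the example of $\|x-y\|^p$ in $\R^2$. \emph{Commun. Math. Sci.} 8 (2010).
\bibitem{Cav} F.~Cavalletti. The Monge problem in Wiener space. \emph{Calc. Var. PDE} 45 (2012).
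\bibitem{CH} F.~Cavalletti, M.~Huesmann. Existence and uniqueness of optimal transport maps. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 32 (2015).
\bibitem{CM} F.~Cavalletti, A.~Mondino. Optimal maps in essentially non-branching spaces. \emph{Commun. Contemp. Math.} 19 (2017).
\bibitem{CDP} T.~Champion, L.~De Pascale. The Monge problem in $\R^d$. \emph{Duke Math. J.} 157 (2011).
\bibitem{CDJ} T.~Champion, L.~De Pascale, P.~Juutinen. The $\infty$-Wasserstein distance: local solutions and existence of optimal transport maps. \emph{SIAM J. Math. Anal.} 40 (2008).
\bibitem{FU} D.~Feyel, A.~S.~\"Ust\"unel. Monge--Kantorovitch measure transportation and Monge--Amp\`ere equation on Wiener space. \emph{Probab. Theory Related Fields} 128 (2004).
\bibitem{GM} W.~Gangbo, R.~J.~McCann. The geometry of optimal transportation. \emph{Acta Math.} 177 (1996).
\bibitem{Gigli} N.~Gigli. Optimal maps in non branching spaces with Ricci curvature bounded from below. \emph{Geom. Funct. Anal.} 22 (2012).
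\bibitem{JS} C.~Jimenez, F.~Santambrogio. Optimal transportation for a quadratic cost with convex constraints and applications. \emph{J. Math. Pures Appl.} 98 (2012).
\bibitem{Kell} M.~Kell. Transport maps, non-branching sets of geodesics and measure rigidity. \emph{Adv. Math.} 320 (2017).
\bibitem{LMX} G.~Liu, M.~Magnabosco, Y.~Xia. On the existence of $L^p$-Optimal Transport maps for norms on $\R^N$. arXiv:2410.22576.
\bibitem{McCann} R.~J.~McCann. A convexity principle for interacting gases. \emph{Adv. Math.} 128 (1997).
\bibitem{Nolot} V.~Nolot. Optimal transport on the classical Wiener space with different norms. arXiv:1111.1938.
\bibitem{PPS} P.~Pegon, D.~Piazzoli, F.~Santambrogio. Full characterization of optimal transport plans for concave costs. arXiv:1311.3406.
\bibitem{RS} T.~Rajala, K.-T.~Sturm. Non-branching geodesics and optimal maps in strong $CD(K,\infty)$-spaces. \emph{Calc. Var. PDE} 50 (2014).
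\bibitem{San} F.~Santambrogio. Absolute continuity and summability of transport densities: simpler proofs and new estimates. \emph{Calc. Var. PDE} 36 (2009).
\bibitem{Villani} C.~Villani. \emph{Optimal transport: old and new}. Springer, 2009.
\bibitem{Clos} Closability of Dirichlet forms and Rademacher's theorem for log-concave measures in Banach spaces. Preprint, arXiv:2612.16454.
\end{thebibliography}

\end{document}
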